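\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\SSS}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\begin{document}

\title[Pseudoisotopy stability with slope one]{Pseudoisotopy Stability with Slope One\\ in Even Dimensions}
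\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of smooth $h$-cobordisms on a simply connected spin manifold of dimension $2n\geq8$ maps to the stable $h$-cobordism space by a $(2n-4)$-connected map. No primes are inverted. For these manifolds this replaces the slope $1/3$ in Igusa's stability theorem by slope $1$.
\end{abstract}

\subjclass[2020]{Primary 57R52; Secondary 19D10, 57R80, 57S05}
\keywords{pseudoisotopy, $h$-cobordisms, stable range, Waldhausen K-theory, higher Franz-Reidemeister torsion, functor homology}

\maketitle

\section*{Introduction}

Higher Franz-Reidemeister torsion is a stable invariant of smooth bundles: it does not change when the fiber is multiplied by a disk. In \cite{I05} it is defined and computed using framed functions, which exist once the fiber has at least the dimension of the base. (See \cite{Go,PZZ} for later developments.) To learn about the diffeomorphisms of a given manifold one must remove the disk factor. The tool for this is Igusa's stability theorem \cite{I88}, which needs the fiber to have about three times the dimension of the base. The same restriction governs most applications of algebraic K-theory to diffeomorphism groups.

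In this paper we remove the factor of three for simply connected spin manifolds of even dimension.

\subsection{The stable range}

For a compact smooth manifold $M$, let $C(M)$ be its group of pseudoisotopies and $H(M)$ its space of $h$-cobordisms, so that $\Omega H(M)\simeq C(M)$. Product with an interval gives the \emph{suspension} $\sigma:H(M)\to H(M\times I)$. The homotopy colimit over all suspensions is the stable space $\cH(M)$. By Waldhausen's theorem \cite{WJR} it is the loop space of the smooth Whitehead space $\Wh(M)$.

Igusa proved that $C(M)\to C(M\times I)$ is $k$-connected if
\begin{equation}\label{eq:igusa}
\dim M\geq\max(2k+7,\,3k+4).
\end{equation}
Our main result is the following.

\begin{thm}[stability theorem]\label{thm:main}
Let $M$ be a compact simply connected spin manifold of dimension $2n\geq8$, with or without boundary. Then
\[
H(M)\to\cH(M)
\]
is $(2n-4)$-connected. In particular,
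\[
\pi_jC(M)\cong\pi_{j+2}\Wh(M)\qquad\text{for } j\leq 2n-6 .
\]
\end{thm}

\begin{rem}[what is not proved]
For odd dimensional disks we obtain split surjectivity on homotopy groups in a range of slope one (Corollary~\ref{cor:disks}), but not injectivity. We do not treat manifolds which are not simply connected or not spin.
\end{rem}

\subsection{Earlier work}

As far as we know, (\ref{eq:igusa}) has remained the best integral range, even for disks. Better ranges are known after small primes are discarded.

Krannich \cite{Kr} related $BC(D^{2n})$ to $\Omega K(\ZZ)$ by maps which are $p$-locally $(2n-4)$-connected for large primes $p$. Krannich and Randal-Williams \cite{KRW} showed that the rational stable range of $d$-dimensional disks is $d$ up to an additive constant. So a range valid in all dimensions cannot have slope greater than one. Goodwillie, Krannich and Kupers \cite{GKK} showed how to pass from disks to simply connected spin manifolds.

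Our overall strategy is Krannich's. It studies $h$-cobordisms through moduli spaces of handlebodies, whose stable homology was computed by Botvinnik and Perlmutter \cite{BP}. The fibration we use is a version of the one in Waldhausen's manifold approach \cite{Wa}. The use of embedding calculus, with its action of the mapping class group, follows \cite{Ku,KuRW,KRW}. What is new is the integral comparison with Waldhausen's $A(\ast)$ described next.

\subsection{Weights}

Let $V$ be the boundary connected sum of $g$ copies of $S^n\times D^{n+1}$, with $g$ large. The moduli space of framed manifolds diffeomorphic to $V$ fibers over the classifying space $B_0$ of framed self-embeddings of $V$. The total space stably has the homology of a component of $QS^0$. The fiber is close to $H(D^{2n})$. Since $\cH(\ast)$ is the fiber of $QS^0\to A(\ast)$, the main task is to show that $B_0$ has the homology of a component of $A(\ast)$ up to degree about $2n$.

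There is a map $B_0\to BGL_g(\SSS)$, where $\SSS$ is the sphere spectrum. It is not even an isomorphism on $\pi_1$. The homotopy groups of its fiber are made from $H=H_n(V)$ and its dual $K$. Rationally, such coefficients can be discarded by comparing the number of $H$'s with the number of $K$'s. We call the difference the \emph{weight}. Integrally this fails: symmetric squares occur, and their subquotients have the wrong weight.

We avoid this by factoring the map into single suspensions. First we multiply the manifold by one interval at a time. Then we suspend its homotopy type one step at a time. The fiber of a single suspension remembers which of two points lies above the other, so tensor squares appear in place of symmetric squares. For tensor powers, weights make sense over $\ZZ$ by a theorem of Scorichenko.

\medskip
Outline:
\begin{enumerate}
\item Spaces of $h$-cobordisms
 \begin{enumerate}
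 \item Known results
 \item Reduction to disks
 \end{enumerate}
\item Weights
 \begin{enumerate}
 \item Tensor coefficients
 \item Odd modules
 \item Admissible spaces
 \end{enumerate}
\item The comparison theorem
 \begin{enumerate}
 \item Statement
 \item Suspension of homotopy equivalences
 \item Suspension of embeddings
 \item Proof of the comparison theorem
 \end{enumerate}
\item Proof of the stability theorem
 \begin{enumerate}
 \item The fiber
 \item The transfer
 \item The torsion map
 \end{enumerate}
\item Applications
 \begin{enumerate}
 \item Disks
 \item Compression of bundles
 \end{enumerate}
\end{enumerate}

\section{Spaces of $h$-cobordisms}

\begin{enumerate}
\item Known results
\item Reduction to disks
\end{enumerate}

We fix $n\geq4$ and put $I=[-1,1]$. A map is \emph{$k$-connected} if it is bijective on $\pi_j$ for $j<k$ and surjective on $\pi_k$. The relative homology of a map $E\to B$ is written $H_\ast(B,E)$. Coefficients are integral unless specified.

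\subsection{Known results}

The group $C(M)$ consists of the diffeomorphisms of $M\times[0,1]$ which are the identity near $M\times0\cup\partial M\times[0,1]$. Suppose $M$ is simply connected of dimension at least $5$. Then $H(M)\simeq BC(M)$ by the $h$-cobordism theorem, and this space is simply connected by Cerf's theorem. After straightening corners, $C(D^d)$ is the group of diffeomorphisms of $D^{d+1}$ fixing a neighborhood of a $d$-disk in the boundary. In this model the suspension is $f\mapsto f\times id_I$.

\begin{thm}[stable theory and finiteness]\label{thm:stable}
\hfill
\begin{enumerate}
\item[a)] \cite{WJR} There are natural equivalences $\cH(M)\simeq\Omega\Wh(M)$ and $A(M)\simeq Q(M_+)\times\Wh(M)$. The space $\cH(M)$ is equivalent to the homotopy fiber of the unit map $Q(M_+)\to A(M)$.
\item[b)] \cite{Dw} The homotopy groups of $A(\ast)$ are finitely generated.
\item[c)] \cite{Ku} The homotopy groups of $H(D^{2n})$ are finitely generated.
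\item[d)] \cite{BCC} For a connected finite complex $Y$, the fiber of $A(\Sigma Y)\to A(\ast)$ is equivalent to $\prod_{k\geq1}Q\big(\Sigma (Y^{\wedge k})_{h\ZZ/k}\big)$.
\end{enumerate}
\end{thm}

Part (c) follows from Kupers' finiteness theorem for the diffeomorphisms of $D^{2n}$ and $D^{2n+1}$, since these are the base and fiber of a fibration with total space $C(D^{2n})$.

\begin{thm}[Goodwillie-Krannich-Kupers]\label{thm:GKK}
Let $M$ be simply connected of dimension $d\geq6$. Let $M'$ be obtained from $M$ by attaching handles of index at least $3$. Then the total homotopy fiber of the square
\[
\begin{CD}
H(M)@>>>H(M')\\ @VVV @VVV\\ \cH(M)@>>>\cH(M')
\end{CD}
\]
is $(d-3)$-connected. So the square induces isomorphisms of relative homotopy groups, in both directions, in degrees $\leq d-2$.
\end{thm}

Indeed, for a single handle the fiber of the top map is the space of concordance embeddings of the cocore, a disk of dimension $p\leq d-3$. Theorem A of \cite{GKK} says that suspension is $(2d-p-5)$-connected on this space, and $2d-p-5\geq d-2$.

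\subsection{Reduction to disks}

\begin{lem}[reduction to disks]\label{lem:reduction}
It suffices to prove Theorem~\ref{thm:main} for $M=D^{2n}$.
\end{lem}

\begin{proof}
The manifold $M$ has a handle decomposition with one $0$-handle and no $1$-handles \cite{Wall}. Let $M_2$ be the union of the handles of index at most $2$. Since $M$ is spin, $M_2$ is a boundary connected sum of copies of $S^2\times D^{2n-2}$. So both $M$ and $D^{2n}$ are obtained from $M_2$ by attaching handles of index at least $3$. By Theorem~\ref{thm:GKK}, the groups $\pi_j(\cH(-),H(-))$ agree for these three manifolds when $j\leq2n-2$.
\end{proof}

The next lemma is a form of Morlet's disjunction lemma.

\begin{lem}[$n$-handles do not matter]\label{lem:morlet}
Let $W$ be obtained from $D^{2n}$ by attaching $n$-handles. Then $H(D^{2n})\to H(W)$ is $(2n-4)$-connected.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:GKK} it suffices to prove this for $\cH$. We have $W\simeq\Sigma Y$ with $Y$ a wedge of $(n-1)$-spheres. In Theorem~\ref{thm:stable}(d) the factors with $k\geq2$ are $(2n-2)$-connected. So $\pi_j(A(W),A(\ast))\cong\pi_j^s(W)$ for $j\leq2n-2$. This group is finitely generated, and by Theorem~\ref{thm:stable}(a) it is the sum of $\pi_j^s(W)$ and $\pi_j(\Wh(W),\Wh(\ast))$. So the second summand is zero.
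\end{proof}

\section{Weights}

\begin{enumerate}
\item Tensor coefficients
\item Odd modules
\item Admissible spaces
\end{enumerate}

This section contains the algebra. Let $H=\ZZ^g$, let $K=\Hom(H,\ZZ)$, and put
\[
T^{a,b}=K^{\otimes a}\otimes H^{\otimes b}.
\]
The \emph{weight} of this $GL_g(\ZZ)$-module is $a-b$. The letter $A$ in a tensor product always denotes an abelian group with trivial action.

\subsection{Tensor coefficients}

Let $\mathcal P$ be the category of finitely generated free abelian groups. A functor $F$ from $\mathcal P$ to abelian groups is \emph{reduced} if $F(0)=0$. It has \emph{degree $\leq e$} if its $(e+1)$-st cross effect vanishes.

Our input is Scorichenko's theorem \cite{FP,Dj}, which extends work of Betley \cite{Be}. Let $F$ be a bifunctor on $\mathcal P^{op}\times\mathcal P$ of finite degree in each variable. The theorem says that the homology of the fiber of $BGL(\ZZ)\to BGL(\ZZ)^+$, with coefficients in $\operatorname{colim}_gF(\ZZ^g,\ZZ^g)$, is the Hochschild homology of $\mathcal P$ with coefficients in $F$.

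\begin{lem}[nonzero weight]\label{lem:GLZ}
For fixed $a,b,q$ the groups $H_q(GL_g(\ZZ);T^{a,b})$ stabilize as $g$ grows. If $a\neq b$ they are zero for large $g$.
\end{lem}

\begin{proof}
Stability is proved in \cite{Dw,vdK}. By Scorichenko's theorem and the Serre spectral sequence, the vanishing follows from
\[
\Tor^{\mathcal P}_\ast\big((Y^\ast)^{\otimes a},Y^{\otimes b}\big)=0 .
\]
This is Pirashvili's lemma, whose proof we recall. Say $a<b$; the other case is symmetric. The diagonal $\mathcal P\to\mathcal P^b$ is adjoint on both sides to direct sum. So the group is
\[
\Tor_\ast^{\mathcal P^b}\big((Y_1^\ast\oplus\cdots\oplus Y_b^\ast)^{\otimes a},\,Y_1\otimes\cdots\otimes Y_b\big).
\]
The first argument is a sum of external tensor products, each of which is constant in some variable. Since $\mathcal P$ has a zero object, $\Tor_\ast^{\mathcal P}(\ZZ,Y)=0$. Now apply the K\"unneth formula.
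\end{proof}

\begin{lem}[tensor powers suffice]\label{lem:poly}
Let $h_q$, $q\geq0$, be additive functors on the category of reduced functors of degree $\leq e$. Suppose they commute with direct sums and take short exact sequences to long exact sequences ending in $h_0$. If $h_q(Y^{\otimes j})=0$ for $q\leq r$ and $1\leq j\leq e$, then $h_q(F)=0$ for $q\leq r$ and all $F$.
\end{lem}

\begin{proof}
A free resolution of $A$ shows that $h_q(Y^{\otimes j}\otimes A)=0$ for $q\leq r$. We use induction on $q$ and, for fixed $q$, on the degree $j$ of $F$. The $j$-th cross effect of $F$ is additive in each variable, so it has the form $Y_1\otimes\cdots\otimes Y_j\otimes A$. The sum map $Y^{\oplus j}\to Y$ gives an exact sequence
\[
0\to F'\to Y^{\otimes j}\otimes A\to F(Y)\to F''\to0 .
\]
The middle map is onto on $j$-th cross effects. So $F''$ has degree $<j$, and $F'$ has degree $\leq j$. By induction $h_q(F'')=0$ and $h_{q-1}(F')=0$. Hence $h_q(F)=0$.
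\end{proof}

We will apply this to the functors
\begin{equation}\label{eq:EM}
Y\mapsto\widetilde H_t\big(K(Y\otimes A,m)\big),\qquad m\geq1 .
\end{equation}
These are reduced of degree $\leq t$, because the $j$-th cross effect is $\widetilde H_t$ of a smash product of $j$ connected spaces.

Let $GL_g(\SSS)$ be the monoid of self-equivalences of a wedge of $g$ sphere spectra. Recall that $A(\ast)\simeq\ZZ\times BGL_\infty(\SSS)^+$.

\begin{lem}[passage to the sphere spectrum]\label{lem:GLS}
Lemma~\ref{lem:GLZ} holds with $GL_g(\ZZ)$ replaced by $GL_g(\SSS)$. In particular, the map from $BGL_g(\SSS)$ to a component of $A(\ast)$ is a homology isomorphism in any given range of degrees when $g$ is large.
\end{lem}

\begin{proof}
We go up the Postnikov tower of $BGL_g(\SSS)$, starting from $BGL_g(\ZZ)$. The $m$-th layer is $K(T^{1,1}\otimes\pi^s_{m-1},m)$. Its reduced homology groups are the functors (\ref{eq:EM}) evaluated at $T^{1,1}$. The modules $T^{a,b}\otimes(T^{1,1})^{\otimes j}$ have the same weight as $T^{a,b}$. Apply Lemma~\ref{lem:poly} to
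\[
h_q(F)=H_q\big(-;T^{a,b}\otimes F(T^{1,1})\big)
\]
on the previous stage, and also to the relative groups of the stabilization map $g\mapsto g+1$. The Serre spectral sequence then carries both assertions to the next stage. Only finitely many stages affect a given degree.
\end{proof}

\subsection{Odd modules}

Let $\Gamma$ be a group mapping onto $GL_g(\ZZ)$, with $g\geq4$.

\begin{defn}[the class $\cK$]
Let $\cK$ be the class of $\Gamma$-modules having a finite filtration whose quotients are subquotients of modules $K^{\otimes a}\otimes A$ with $1\leq a\leq3$. It is closed under submodules, quotients and extensions.
\end{defn}

\begin{lem}[submodules are subfunctors]\label{lem:sub}
Every module in $\cK$ has a finite filtration whose quotients have the form $F(K)$, with $F$ reduced of degree $\leq3$.
\end{lem}

\begin{proof}
Let $F$ have degree $\leq3$. We claim that every $GL_g(\ZZ)$-submodule of $F(\ZZ^g)$ is invariant under all endomorphisms of $\ZZ^g$. It is then the value at $\ZZ^g$ of the subfunctor which it generates, and the lemma follows.

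Given $w\in\ZZ$ and $t\in\{0,1\}^4$, define a matrix $c(t)$ by
\[
c(t)e_i=(1-t_i)e_{i+1}\quad(i=1,2,3),\qquad c(t)e_4=(1-w)(1-t_4)e_1,
\]
and $c(t)e_i=0$ for $i>4$. The matrix $u(t)=1-c(t)$ is an affine function of $t$. Since $F$ has degree $\leq3$,
\[
\sum_t(-1)^{t_1+t_2+t_3+t_4}F(u(t))=0 .
\]
For $t\neq0$ the matrix $c(t)$ is nilpotent, so $u(t)$ is invertible. Hence the submodule is invariant under $u(0)$, whose Smith normal form is $\operatorname{diag}(w,1,\dots,1)$. These diagonal matrices and $GL_g(\ZZ)$ generate all integer matrices under multiplication.
\end{proof}

\begin{defn}[odd module]\label{def:odd}
A $\Gamma$-module $\pi$ is \emph{odd} if, modulo the Serre class $\cK$, it is isomorphic to a module $U=T^{2,1}\otimes A$ or $U=T^{1,2}\otimes A$. Equivalently, there is a submodule $\rho\subseteq\pi\oplus U$ such that both projections have kernel and cokernel in $\cK$.
\end{defn}

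The second description shows that the notion is unchanged if $\Gamma$ is replaced by a group mapping onto it. The first shows that, if $\pi$ is odd, so are the kernel and cokernel of multiplication by an integer on $\pi$.

\subsection{Admissible spaces}

We consider connected spaces $B$, one for each $g\geq4$, with maps $B\to BGL_g(\SSS)$ which are surjective on $\pi_1$.

\begin{defn}[admissible space]
We call $B$ \emph{admissible} if, for each $(a,b)$ and all sufficiently large $g$,
\[
H_q\big(BGL_g(\SSS),B;T^{a,b}\big)=0
\quad
\begin{cases}
\text{for } q\leq n-1 &\text{if $a-b$ is odd,}\\
\text{for } q\leq 2n-3 &\text{if $a-b$ is even and $\geq0$.}
\end{cases}
\]
\end{defn}

By Lemma~\ref{lem:GLS}, an admissible space satisfies, for large $g$,
\begin{equation}\label{eq:absolute}
H_p(B;T^{a,b})=0
\quad
\begin{cases}
\text{for } p\leq n-2 &\text{if $a-b$ is odd,}\\
\text{for } p\leq 2n-4 &\text{if $a-b$ is even and $>0$.}
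\end{cases}
\end{equation}

\begin{prop}[admissible layers]\label{prop:layers}
Let $B$ be admissible and let $E\to B$ be a fibration whose fiber $\Phi$ is one of the following, with the indicated action of $\pi_1B$.
\begin{enumerate}
\item[(I)] $\Phi=K(K\otimes K\otimes A,m)$ with $m\geq1$.
\item[(II)] $\Phi=K(\pi,m)$ with $\pi$ odd and $m\geq n-1$.
\item[(III)] $\Phi$ is $(2n-4)$-connected.
\end{enumerate}
Then $E$ is admissible.
\end{prop}

\begin{proof}
Let $T=T^{a,b}$. We use the spectral sequence
\[
H_p\big(B;T\otimes\widetilde H_t(\Phi)\big)\Rightarrow H_{p+t+1}(B,E;T).
\]
We must show that the left side vanishes for $p+t\leq n-2$ when the weight of $T$ is odd, and for $p+t\leq2n-4$ when it is even and nonnegative. In case (III) this is clear.

In case (I), $\widetilde H_t(\Phi)$ is the functor (\ref{eq:EM}) evaluated at $K\otimes K$. For $j\geq1$ the weight of $T\otimes(K\otimes K)^{\otimes j}$ is odd in the first situation, and even and positive in the second. Apply (\ref{eq:absolute}) and Lemma~\ref{lem:poly}.

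In case (II) only $t\geq n-1$ occurs. So there is nothing to prove for odd weight. For even weight we may assume $p\leq n-3$ and $t\leq2n-4<2m$. In this range $H_t(\Phi)$ is the stable homology of an Eilenberg-MacLane spectrum. It sits in a natural exact sequence
\[
0\to\pi\otimes A_{t-m}\to H_t(\Phi)\to\Tor(\pi,A_{t-m-1})\to0,
\]
where $A_i=H_i(H\ZZ)$ is finitely generated. The outer terms are finite sums of odd modules. So it suffices to show that $H_p(B;T\otimes\pi')=0$ for $p\leq n-3$ and every odd $\pi'$.

Take $U$ and $\rho$ for $\pi'$ as in Definition~\ref{def:odd}. The group $H_p(B;T\otimes U)$ vanishes for $p\leq n-2$, since the total weight is odd. If $\kappa\in\cK$, then $H_p(B;T\otimes\kappa)$ also vanishes for $p\leq n-2$. This follows from Lemmas~\ref{lem:sub} and~\ref{lem:poly}, since $T\otimes K^{\otimes j}$ has positive weight for $j\geq1$. The long exact sequences now give vanishing for $p\leq n-3$, first for the image of $\rho$ in $U$, then for $\rho$, then for its image in $\pi'$, and finally for $\pi'$.

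In each case we have used (\ref{eq:absolute}) only for a finite set of pairs, and this set does not depend on $g$.
\end{proof}

\section{The comparison theorem}

\begin{enumerate}
\item Statement
\item Suspension of homotopy equivalences
\item Suspension of embeddings
\item Proof of the comparison theorem
\end{enumerate}

\subsection{Statement}

Let $V=\natural^gS^n\times D^{n+1}$. Write $\partial V=D\cup W$, where $D$ is a $2n$-disk and $V$ has a corner along $\partial D$. Then $V$ is obtained from a collar on $D$ by attaching $g$ handles of index $n$. Put $X=V/D\simeq\bigvee^gS^n$ and identify $H$ with $H_n(X)$. Let $V_N=V\times I^N$. We frame $V$ by its standard embedding in $\RR^{2n+1}$.

We use the following topological monoids. All maps are required to be the identity near $D$ or $D\times I^N$.
\begin{enumerate}
\item $\Diff$ is the group of diffeomorphisms of $V$.
\item $\Emb_N$ consists of the self-embeddings of $V_N$ which are homotopy equivalences.
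\item $\Bun_N$ consists of the bundle maps $TV_N\to TV_N$ which cover homotopy equivalences.
\item $G$ consists of the homotopy equivalences of $V$.
\end{enumerate}
The derivative gives $\Emb_N\to\Bun_N$, and the framing gives $G\to\Bun_N$. Define homotopy pull-backs
\[
\cM=B\Diff\times_{B\Bun_0}BG,\qquad B_N=B\Emb_N\times_{B\Bun_N}BG .
\]
Thus $\cM$ is the Borel construction for the action of $\Diff$ on the space of framings of $V$ which are standard near $D$. Product with $I$ and passage to the spectrum $\Sigma^{-n}\Sigma^\infty X$ give maps
\begin{equation}\label{eq:tower}
\cM\to B_0\to B_1\to B_2\to\cdots\to BG\to BGL_g(\SSS).
\end{equation}

By the Smale-Hirsch theorem and general position, $\Emb_N\to\Bun_N$ is $N$-connected. Also $\pi_0\Diff\to\pi_0\Emb_0$ is onto, as we recall in Lemma~\ref{lem:fiber}. It follows that all of the monoids are grouplike, all spaces in (\ref{eq:tower}) are connected, and the fiber of $B_N\to BG$ is $N$-connected. The group
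\[
\Gamma=\pi_1\cM
\]
maps onto the fundamental group of every space in (\ref{eq:tower}). Its elements are represented by diffeomorphisms which preserve the framing up to homotopy.

\begin{thm}[comparison theorem]\label{thm:comparison}
The space $B_0$ is admissible. In particular, for large $g$,
\[
H_q\big(BGL_g(\SSS),B_0\big)=0\qquad\text{for } q\leq2n-3 .
\]
\end{thm}

\subsection{Suspension of homotopy equivalences}

Let $G^i$ be the monoid of pointed self-equivalences of $\Sigma^iX$. Then $G\simeq G^0$, and $GL_g(\SSS)$ is the homotopy colimit of the $G^i$.

\begin{lem}[one suspension of a space]\label{lem:space}
For $m\leq2n-2$, the $m$-th homotopy group of the fiber of $BG^i\to BG^{i+1}$ is the $GL_g(\ZZ)$-module
\[
T^{1,2}\otimes\pi^s_{m-n-i}.
\]
\end{lem}

\begin{proof}
Put $Y=\Sigma^iX$ and $\nu=n+i$. The group in question is
\[
\pi_m\big(\Map_\ast(Y,\Omega\Sigma Y),\Map_\ast(Y,Y)\big),
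\]
based at the identity. These mapping spaces are loop spaces, since $Y$ is a suspension. Every element of $GL_g(\ZZ)$ is represented by a suspension. So translation to the component of the constant map is equivariant, and identifies the group with $K\otimes\pi_{m+\nu}(\Omega\Sigma Y,Y)$.

For $t\leq3\nu-2$, the James construction and the Blakers-Massey theorem give natural isomorphisms
\[
\pi_t(\Omega\Sigma Y,Y)\cong\pi_t(Y\wedge Y)\cong H\otimes H\otimes\pi^s_{t-2\nu}.\qedhere
\]
\end{proof}

\subsection{Suspension of embeddings}

Put $d=\dim V_N=2n+1+N$. Let $R_N$ be the homotopy fiber of $\Emb_N\to\Bun_N$ over the identity. The $m$-th homotopy group of the fiber of $B_N\to B_{N+1}$ is $\pi_m(R_{N+1},R_N)$, and $\Gamma$ acts on it by conjugation.

\begin{prop}[one suspension of a manifold]\label{prop:manifold}
\hfill
\begin{enumerate}
\item[a)] For $1\leq m\leq n-2$ there is an equivariant isomorphism of groups
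\[
\pi_m(R_{N+1},R_N)\cong K\otimes K\otimes\pi^s_{m-1-N}.
\]
\item[b)] For $n-1\leq m\leq2n-4$ the module $\pi_m(R_{N+1},R_N)$ is odd.
\end{enumerate}
\end{prop}

Let $\Emb(V,V_N)$ be the space of embeddings which agree near $D$ with the inclusion of $V=V\times0$. By the tubular neighborhood theorem, restriction to $V\times0$ identifies $R_N$ with the homotopy fiber of the map from $\Emb(V,V_N)$ to the corresponding space of immersions. This identification respects suspension and conjugation by diffeomorphisms of $V$. So does the following tower.

\begin{thm}[embedding calculus \cite{We,GW,GK}]\label{thm:calculus}
The space $\Emb(V,V_N)$ maps to a tower of spaces $T_k$, $k\geq1$, where $T_1$ is the space of immersions.
\begin{enumerate}
\item[a)] The map $\Emb(V,V_N)\to T_k$ is $(k(d-n-2)-n+1)$-connected.
\item[b)] For $k\geq2$, the homotopy fiber $L_k^N$ of $T_k\to T_{k-1}$ over the inclusion is a space of sections of a fibration over the unordered configuration space $\Conf_k(V)/\Sigma_k$. The fiber $\Phi_k^N$ over a configuration $c$ is the total homotopy fiber of the cube $c'\mapsto\Emb(c',V_N)$, $c'\subseteq c$. The sections are required to equal the base section near the fat diagonal and wherever a point of $c$ is near $D$.
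\end{enumerate}
\end{thm}

Write $\nabla$ for the region where the sections are prescribed. For any such section space, with fiber $\Phi$, there is the Federer spectral sequence
\begin{equation}\label{eq:federer}
H^p\big(\Conf_k(V)/\Sigma_k,\nabla;\pi_q\Phi\big)\Rightarrow\pi_{q-p}(\text{sections}).
\end{equation}
In our cases it is $\Gamma$-equivariant by naturality; compare \cite{KuRW}. The ordered space $\Conf_k(V)$ is simply connected, so the coefficients are given by $\Sigma_k$-modules. By excision, the cohomology in (\ref{eq:federer}) is the reduced $\Sigma_k$-equivariant cohomology of $X^{\wedge k}/\Delta$, where $\Delta$ is the fat diagonal. The action on this space is free away from the base point. So the cohomology vanishes for $p>kn$.

\begin{lem}[three points]\label{lem:three}
Let $S_N$ be the homotopy fiber of $R_N\to L_2^N$. Then $S_N$ is $(n-2)$-connected, and $\pi_jS_N\in\cK$ for $j\leq2n-3$.
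\end{lem}

\begin{proof}
Theorem~\ref{thm:calculus}(a) with $k=2$ gives the connectivity. With $k=3$ it shows that $\pi_jS_N\cong\pi_jL_3^N$ for $j\leq2n-3$.

The space $\Phi_3^N$ is the total fiber of the square formed by $V_N$ and the complements of one or both of two given points. Up to homotopy, this is the square obtained from $X\vee S^{d-1}\vee S^{d-1}$ by collapsing spheres. By the Hilton-Milnor theorem, $\pi_\ast\Phi_3^N$ is the sum of the terms belonging to basic products which involve both spheres. Those which also involve $X$ begin in degree $2d+n-4\geq5n-2$. So for $q\leq5n-3$ the group $\pi_q\Phi_3^N$ comes from a disk in $V_N$, which we may take near $D$. Hence $\Gamma$ acts trivially on it. Since $p\leq3n$, only these values of $q$ contribute to $\pi_jL_3^N$ for $j\leq2n-3$.

The small diagonal $X\subset\Delta$ has quotient a wedge of three copies of $(X\wedge X)/X$. So $\widetilde H^\ast(X^{\wedge3}/\Delta;A)$ lies in $\cK$. The equivariant cohomology is computed by a spectral sequence from the $\Sigma_3$-cohomology of these modules. Its terms are subquotients of finite sums of them, so they lie in $\cK$. Now apply (\ref{eq:federer}).
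\end{proof}

Let $\Pi_i=\pi_i^s((\Omega V)_+)$. The evaluation map $\Sigma\Omega V\to V$ is $(2n-1)$-connected. So, as a $\Gamma$-module,
\begin{equation}\label{eq:Pi}
\Pi_i\cong\pi_i^s\oplus\big(H\otimes\pi^s_{i+1-n}\big)\qquad\text{for } i\leq2n-3 .
\end{equation}

\begin{lem}[two points]\label{lem:two}
For $1\leq m\leq2n-3$ there is an equivariant exact sequence
\[
K\otimes\Pi_{m+1-n-N}\to K\otimes K\otimes\Pi_{m-1-N}\to\pi_m(L_2^{N+1},L_2^N)\to K\otimes\Pi_{m-n-N}.
\]
For $m=1$ this means that the middle map is a bijection of sets.
\end{lem}

\begin{proof}
The homotopy fiber of $L_2^N\to L_2^{N+1}$ is a section space as in (\ref{eq:federer}). Its fiber $\Psi$ is the homotopy fiber of
\[
\Conf_2(V_N)\to\Conf_2(V_N\times I).
\]
Let $Z_+$ and $Z_-$ be the sets of pairs in $\Conf_2(V_N\times I)$ whose first point is directly above, respectively directly below, the second. They are disjoint closed submanifolds of codimension $d$, each homotopy equivalent to $V$. Their normal bundles are trivialized by the framing. Their complement deformation retracts to $\Conf_2(V_N)$.

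Consequently $\Psi$ is $(d-2)$-connected, and its suspension is the wedge of the Thom spaces of the trivial $d$-plane bundles over the homotopy fibers of the inclusions of $Z_+$ and $Z_-$. Each of these two fibers maps to $\Omega V$ by a $(d-1)$-connected map, because $\Conf_2(V_N\times I)\to(V_N\times I)^2$ is $d$-connected. By the Freudenthal theorem,
\[
\pi_q\Psi\cong\Pi_{q+1-d}\oplus\Pi_{q+1-d}\qquad\text{for } q\leq2d-4 .
\]
This is $\Gamma$-equivariant, since $\Gamma$ preserves the framing up to homotopy. Larger $q$ contribute to (\ref{eq:federer}) only in total degree $\geq2d-3-2n\geq2n-1$.

Exchanging the two points exchanges $Z_+$ and $Z_-$. So the coefficient system is \emph{induced} from the ordered configuration space. The terms of (\ref{eq:federer}) are therefore the nonequivariant groups
\[
\widetilde H^p\big((X\wedge X)/X;\Pi_{q+1-d}\big).
\]
These are $K\otimes K\otimes\Pi_{q+1-d}$ for $p=2n$ and $K\otimes\Pi_{q+1-d}$ for $p=n+1$. They vanish otherwise. The spectral sequence thus has two columns, and total degree $m-1$ gives the stated sequence.

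For $m=1$ we are classifying sections of a fibration with $(d-2)$-connected fiber over a pair of cohomological dimension $2n\leq d-1$. They are classified by the primary obstruction, which gives the bijection.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:manifold}]
By Lemma~\ref{lem:three}, the map
\[
\pi_m(R_{N+1},R_N)\to\pi_m(L_2^{N+1},L_2^N)
\]
is bijective for $m\leq n-2$. It is an isomorphism modulo $\cK$ for $n-1\leq m\leq2n-4$. Now use Lemma~\ref{lem:two} and (\ref{eq:Pi}). For $m\leq n-2$ the outer terms vanish and $\Pi_{m-1-N}=\pi^s_{m-1-N}$. For $m\leq2n-4$ the outer terms lie in $\cK$, and the second term is the sum of a module in $\cK$ and $T^{2,1}\otimes\pi^s_{m-n-N}$.

It remains to check, when $m=1$ and $N=0$, that the bijection
\[
\kappa:\pi_1(R_1,R_0)\to K\otimes K
\]
is a homomorphism. Here the group law on the left is composition.

Consider a path $f_t$ in $\Emb_1$ with both ends in $\Emb_0$, together with a deformation of the path of derivatives into $\Bun_0$, fixing its ends. Pull back the Thom class of $Z_+$ along
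\[
(x,y,t)\mapsto\big(f_t(x,0),f_t(y,0)\big).
\]
The result is trivialized at $t=0,1$ and near $D$. The deformation of the derivatives trivializes it near the diagonal. So we get a class in
\[
H^{2n+1}\big((\Conf_2(V),\nabla)\times([0,1],\{0,1\})\big)=K\otimes K .
\]
It counts the moments at which one handle passes over another. It is additive under concatenation of paths. Precomposition with $e\times id$, for $e\in\Emb_0$, changes it by $e^\ast$.

The elements of $\pi_1(R_1,R_0)$ are represented by such paths starting at the identity, and for these the class is the primary obstruction $\kappa$. Let $f_t$, $f'_t$ be two of them, with $f_1=e\times id$. The product $f'_tf_t$ is homotopic to $f_t$ followed by $f'_t\circ(e\times id)$. Since $e$ is homotopic to the identity, $e^\ast=1$. So $\kappa$ is additive.
\end{proof}

\subsection{Proof of the comparison theorem}

The space $BGL_g(\SSS)$ is admissible. We reach $B_0$ from it through the maps
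\[
B_0\to\cdots\to B_{2n}\to BG^0\to\cdots\to BG^n\to BGL_g(\SSS).
\]
The fibers of $BG^n\to BGL_g(\SSS)$ and $B_{2n}\to BG^0$ are $(2n-4)$-connected, so they have type (III) in Proposition~\ref{prop:layers}.

Factor each remaining map by its Moore-Postnikov tower through degree $2n-4$. What is left over has type (III). By Lemma~\ref{lem:space}, the nonzero layers of $BG^i\to BG^{i+1}$ have type (II). By Proposition~\ref{prop:manifold}, the layers of $B_N\to B_{N+1}$ have type (I) in degrees $m\leq n-2$ and type (II) in the other degrees. The number of layers does not depend on $g$. So $B_0$ is admissible by Proposition~\ref{prop:layers}. \qed

\section{Proof of the stability theorem}

\begin{enumerate}
\item The fiber
\item The transfer
\item The torsion map
\end{enumerate}

By Lemma~\ref{lem:reduction} we may take $M=D^{2n}$. Let $Q_0$ and $A_0$ be the base point components of $QS^0$ and $A(\ast)$. We translate all maps from connected spaces into these components. Let $\mathcal F$ be the homotopy fiber of the unit map $Q_0\to A_0$. This is a map of infinite loop spaces and an isomorphism on $\pi_1=\ZZ/2$. So it is a principal fibration with connected fiber, and $\pi_1A_0$ acts trivially on $H_\ast(\mathcal F)$.

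\subsection{The fiber}

Regard $C(W)$ as the subgroup of $\Diff$ supported in a collar of $W$. Choose a disk $D^{2n}\subset W$.

\begin{lem}[fiber over the embeddings]\label{lem:fiber}
The map $\pi_0\Diff\to\pi_0\Emb_0$ is onto, and the homotopy fiber of $\cM\to B_0$ is $H(W)=BC(W)$. For $i\leq2n-4$, the map $H_i(H(D^{2n}))\to H_i(H(W))$ is onto and $\Gamma$ acts trivially on its target.
\end{lem}

\begin{proof}
Let $V'\subset V$ be the closure of the complement of the collar. Restriction identifies $\Emb_0$, up to homotopy, with the space of embeddings $V'\to V-W$ which are homotopy equivalences and are standard near $D$. The complement of such an embedding is simply connected by general position. By excision it is an $h$-cobordism, so it is a product. By isotopy extension, $\Diff$ therefore fibers over this space of embeddings, with fiber $C(W)$.

So the fiber of $B\Diff\to B\Emb_0$, which is also that of $\cM\to B_0$, is $BC(W)$. The map from $BC(W)$ to the fiber comes from the fact that $C(W)$ lies in the contractible monoid of self-embeddings supported in the collar.

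An element of $\Gamma$ is represented by a diffeomorphism which is a product on the collar and fixes the chosen disk in $W$. It acts on $C(W)$ by conjugation and commutes with $C(D^{2n})$. Lemma~\ref{lem:morlet} completes the proof.
\end{proof}

\subsection{The transfer}

A bundle of compact smooth manifolds over $B$ has a Becker-Gottlieb transfer. Composing with the projection of the total space to a point gives a map $\tr:B\to QS^0$. It is additive for unions of bundles and is unchanged, up to homotopy, by product with $I$. We need two theorems.

\begin{thm}[Botvinnik-Perlmutter \cite{BP}]\label{thm:BP}
For $n\geq4$, the colimit of the groups $H_i(\cM)$ under boundary connected sum with $S^n\times D^{n+1}$ is isomorphic to $H_i(Q_0)$.
\end{thm}

This is their theorem for tangential structures with $n$-connected total space, in the case of framings. It is used in this form in \cite{KRW}.

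\begin{thm}[Dwyer-Weiss-Williams \cite{DWW}, see also \cite{RS}]\label{thm:DWW}
For a bundle $E\to B$ of compact smooth manifolds, the composite of $\tr:B\to QS^0$ with the unit $QS^0\to A(\ast)$ is homotopic to the map which classifies the family of finite spectra $\Sigma^\infty(E_b)_+$.
\end{thm}

\begin{lem}[transfer in large genus]\label{lem:transfer}
For $g$ large and $i\leq2n-4$, the map $\tr_\ast:H_i(\cM)\to H_i(Q_0)$ is onto. It is injective on the image of $H_i(H(D^{2n}))$.
\end{lem}

\begin{proof}
Take $g$ disjoint little $2n$-disks in a face of $D^{2n+1}$, and attach a framed copy of $S^n\times D^{n+1}$ along each. This defines a map $\Conf_g(\RR^{2n})/\Sigma_g\to\cM$. By additivity, the transfer of the resulting bundle is, up to translation, $(-1)^n$ times the transfer of the tautological $g$-fold covering. The map $\Conf_g(\RR^{2n})/\Sigma_g\to B\Sigma_g$ is $(2n-1)$-connected. So $\tr_\ast$ is onto for large $g$ by the Barratt-Priddy-Quillen theorem.

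By additivity again, $\tr_\ast$ is compatible with increasing $g$. In the colimit it is a surjection between isomorphic finitely generated groups, by Theorem~\ref{thm:BP}. So it is an isomorphism there. The kernel of $H_i(H(D^{2n}))\to H_i(Q_0)$ is finitely generated by Theorem~\ref{thm:stable}(c). It dies in the colimit, hence in $H_i(\cM)$ for large $g$.
\end{proof}

\subsection{The torsion map}

Let $\chi:BGL_g(\SSS)\to A_0$ send a spectrum $Y$ to the class of $\SSS\vee\Sigma^nY$. It differs from the canonical map by a self-equivalence of $A_0$. Fix $g$ so large that Lemma~\ref{lem:transfer} holds and
\begin{equation}\label{eq:AB}
H_i(A_0,B_0)=0\qquad\text{for } i\leq2n-3 .
\end{equation}
This is possible by Theorem~\ref{thm:comparison} and Lemma~\ref{lem:GLS}. Using (\ref{eq:igusa}), fix $N$ so large that $H(D^{2n+N})\to\cH(\ast)$ is $2n$-connected.

Let $\Diff_N$ be the group of diffeomorphisms of $V_N$ which are the identity near $D\times I^N$. For the universal bundle over $B\Diff_N$, the family $\Sigma^\infty(V_N)_+$ splits as $\SSS\vee\Sigma^\infty X$. So Theorem~\ref{thm:DWW} gives a homotopy making the square
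\begin{equation}\label{eq:square}
\begin{CD}
B\Diff_N@>{\tr}>>Q_0\\ @VVV @VVV\\ BGL_g(\SSS)@>{\chi}>>A_0
\end{CD}
\end{equation}
commute. Choose one and pull it back along $\cM\to B\Diff_N$. We obtain a map over $B_0$,
\[
\cM\to P=B_0\times_{A_0}Q_0 .
\]
On fibers it gives $H(W)\to\mathcal F$. Call the restriction of this to $H(D^{2n})$ the \emph{torsion map}
\[
\tau:H(D^{2n})\to\mathcal F .
\]

\begin{lem}[torsion is stable]\label{lem:factor}
Up to homotopy, $\tau$ factors through the suspension $\sigma^N:H(D^{2n})\to H(D^{2n+N})$.
\end{lem}

\begin{proof}
Let $J\subset V$ be the part of the collar lying over the chosen disk in $W$. Let $C_N\subset\Diff_N$ be the subgroup supported in $J\times I^N$. Then $C_N\simeq C(D^{2n+N})$, and $C_0\to C_N$ induces $\sigma^N$.

The group $C_N$ lies in the monoid of continuous self-maps of $V_N$ which preserve $J\times I^N$ and are the identity outside it. This monoid is contractible. So $BC_N$ maps to the homotopy fiber of the left arrow of (\ref{eq:square}), and from there to $\mathcal F$. On $BC_0$ this agrees with the map defining $\tau$. Indeed, both null-homotopies are obtained inside the contractible monoid of self-maps supported in the product of the collar with $I^N$.
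\end{proof}

\begin{prop}[torsion is highly connected]\label{prop:torsion}
The map $\tau$ is $(2n-4)$-connected.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:morlet} it suffices to prove this for $H(W)\to\mathcal F$. The source is simply connected and the target is a connected loop space. So it suffices to show that $H_q(\mathcal F,H(W))=0$ for $q\leq2n-4$. Suppose not, and let $q\leq 2n-4$ be the least degree in which this group is nonzero.

The relative Serre spectral sequence over $B_0$ gives
\begin{equation}\label{eq:coinv}
H_q(P,\cM)=H_q(\mathcal F,H(W))_\Gamma .
\end{equation}
The module $H_q(\mathcal F,H(W))$ is an extension of a submodule of $H_{q-1}(H(W))$ by a quotient of $H_q(\mathcal F)$. The group $\Gamma$ acts trivially on both of these. So the module has a nonzero trivial quotient, and (\ref{eq:coinv}) is nonzero.

Now consider the boundary map
\[
\partial:H_q(P,\cM)\to H_q(Q_0,\cM)\to H_{q-1}(\cM).
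\]
The fibration $P\to B_0$ is pulled back from $Q_0\to A_0$. So (\ref{eq:AB}) gives $H_{q+1}(Q_0,P)=0$, and the first arrow is injective. The second is injective because $\tr_\ast$ is onto in degree $q$. Thus $\partial\neq0$.

By (\ref{eq:coinv}), the image of $\partial$ lies in the image of $H_{q-1}(H(W))$. By Lemma~\ref{lem:fiber} this is the image of $H_{q-1}(H(D^{2n}))$. The image of $\partial$ also lies in the kernel of $\tr_\ast$. By Lemma~\ref{lem:transfer} it is zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $j\leq2n-4$. By Lemma~\ref{lem:factor}, $\tau$ factors on homotopy groups as
\[
\pi_jH(D^{2n})\xrightarrow{\sigma^N}\pi_jH(D^{2n+N})\longrightarrow\pi_j\mathcal F .
\]
The composite is onto, so the second map is onto. By the choice of $N$ and Theorem~\ref{thm:stable}(a),(b), its source and target are isomorphic finitely generated abelian groups. So the second map is an isomorphism. Hence $\sigma^N$ is $(2n-4)$-connected, and so is $H(D^{2n})\to\cH(\ast)$. Lemma~\ref{lem:reduction} gives the general case.
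\end{proof}

\begin{rem}[where parity is used]
The proof of the comparison theorem shows that every $B_N$ is admissible, whatever the parity of $N$. The restriction to even dimensions enters through Theorem~\ref{thm:BP}. We do not know its analogue for the even dimensional handlebodies $V\times I$.
\end{rem}

\section{Applications}

\begin{enumerate}
\item Disks
\item Compression of bundles
\end{enumerate}

\subsection{Disks}

\begin{cor}[pseudoisotopies of disks]\label{cor:disks}
\hfill
\begin{enumerate}
\item[a)] If $d\geq8$ is even, then $\pi_jC(D^d)\cong\pi_{j+2}\Wh(\ast)$ for $j\leq d-6$.
\item[b)] If $d\geq9$ is odd, then the suspension $\pi_jC(D^d)\to\pi_{j+2}\Wh(\ast)$ is split surjective for $j\leq d-7$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (a) is Theorem~\ref{thm:main}. For (b), the isomorphism of (a) in dimension $d-1$ factors through $\pi_jC(D^d)$.
\end{proof}

\begin{eg}[torsion classes]
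The groups $\pi_\ast\Wh(\ast)$ are computed in \cite{Ro,BM}. For a regular prime $p\geq5$, the first $p$-torsion is $\ZZ/p$ in degree $4p-2$. So $\pi_{4p-4}C(D^d)$ contains an element of order $p$ for every $d\geq4p+2$. In the range (\ref{eq:igusa}), suspension is known to be onto in this degree only for $d\geq12p-8$.
\end{eg}

Smoothing theory \cite{BL} identifies $\pi_jC(D^d)$ with $\pi_{j+d+2}(\Top(d+1)/\Top(d),S^d)$, where $\Top(d)$ is the homeomorphism group of $\RR^d$. So we get the following.

\begin{cor}[homeomorphisms of Euclidean space]
For $n\geq4$ and $2\leq i\leq2n-4$,
\[
\pi_{2n+i}\big(\Top(2n+1)/\Top(2n),\,S^{2n}\big)\cong\pi_i\Wh(\ast).
\]
\end{cor}

\subsection{Compression of bundles}

Finally we return to the problem of removing the disk factor.

\begin{cor}[compression]
Let $M^{2n}$ be as in Theorem~\ref{thm:main}, and let $B$ be a compact manifold of dimension at most $2n-4$. Every smooth bundle of $h$-cobordisms on $M\times I^N$ over $B$ is stably isomorphic to a bundle of $h$-cobordisms on $M$. If $\dim B\leq2n-5$, this bundle is unique up to isomorphism. The two bundles have the same relative higher Franz-Reidemeister torsion.
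\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} and obstruction theory, $[B,H(M)]\to[B,\cH(M)]$ is onto for $\dim B\leq2n-4$ and bijective for $\dim B\leq2n-5$. Higher torsion is unchanged by suspension \cite{I05}.
\end{proof}

For these bundles, then, the condition for desuspension is the condition for the existence of a fiberwise framed function, up to an additive constant.

\end{document}
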